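\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\LARGE\bf Cumulants Determine the Law\\[2mm] of a Gaussian Polynomial}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

{\small\noindent{\bf Abstract:} We prove that two polynomials in finitely many Gaussian variables, of any degrees, have the same law as soon as they have the same cumulants. This holds although such laws are typically indeterminate in the sense of the moment problem. The law is recovered by an explicit summation formula, which depends neither on the degree nor on the number of variables. We deduce that equality in law and independence are each decided by finitely many cumulants, and we bound the Wasserstein distance in terms of cumulants. The formula extends to semialgebraic functionals and to iterated Brownian integrals of every order.}

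\section{Introduction}

The {\sl method of moments and cumulants} is among the oldest ways of studying non-linear functionals of a Gaussian field (see e.g. Janson \cite{Janson}). It has two steps: one computes the cumulants, and one then passes from the cumulants to the law.

The first step is now well understood. In \cite{NPcum}, Nourdin and Peccati use integration by parts to express all the cumulants of a smooth functional through Malliavin operators, and those of a multiple integral through contractions of its kernel. The second step has been carried out with great success for targets of degree one or two. Two moments characterize normal convergence on a fixed Wiener chaos \cite{NuaPec,AMMP}; Gamma targets are treated in \cite{NPgamma}; and \cite{NouPoly} shows that, inside the second chaos, finitely many cumulants characterize convergence to any quadratic form of finite rank.

From degree three on, the second step meets a classic obstruction. Berg \cite{Berg} proved that the cube of a normal variable is not determined by its moments, and Slud \cite{Slud} extended this to wide classes of Gaussian polynomials, including all those of odd degree at least three. Higher degrees have therefore been approached by other means. For instance, \cite{NNP} obtains asymptotic independence of multiple integrals without using determinacy; \cite{AGG} constructs Stein operators for polynomial targets; and \cite{Assaad} recovers a polynomial from the mixed moments of its values at several correlated Gaussian vectors, which carry more information than its law.

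However, the laws that witness indeterminacy are obtained by perturbing a density. They do not tell us whether {\sl two Gaussian polynomials} can have the same cumulants and different laws. The purpose of this paper is to show that they cannot.

Our main result is an {\sl inversion formula} (Theorem \ref{T:main}). Put $\ell_0=\ell_1=\ell_2=0$ and $\ell_k=k\log k\log\log k$ for $k\geq3$. If $F$ is any real polynomial in finitely many jointly Gaussian variables, then
\begin{equation}\label{inversion}
E[e^{itF}]=\lim_{\e\downarrow0}\ \sum_{k=0}^\infty\frac{(it)^k}{k!}\,E[F^k]\,e^{-\e\ell_k},\qquad t\in\R.
\end{equation}
No homogeneity, positivity or non-degeneracy is assumed. When $F$ has degree at least three, the series with $\e=0$ diverges for every $t\neq0$. Among the consequences of our analysis are the following: the law of a polynomial of degree at most $d$ in $n$ Gaussian variables is determined, within that class, by at most $4\binom{n+d}{d}+2$ moments; closeness of finitely many cumulants implies closeness in Wasserstein distance, at a power rate; and two polynomial vectors are independent if and only if finitely many of their mixed cumulants vanish. To our knowledge, these facts were not known in general degree. We also prove (\ref{inversion}) for iterated Brownian integrals, whose kernels typically have infinite rank. We make no claim about arbitrary kernels of infinite rank.

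Several ingredients come from elsewhere. The weights $e^{-\e\ell_k}$ were introduced by Hardy \cite{Hardy} in order to sum Euler's divergent series, and were applied to general asymptotic series by Jurkat \cite{Jurkat}. Summability is also known for formal solutions of linear differential equations \cite{BBRS} and for integrals over steepest descent cycles \cite{Pham}. The difficulty here is to identify the sum with the integral over the {\sl real} space, for a polynomial that may grow at many different rates in different directions. To do so we use resolution of singularities, whose role in the study of complex powers goes back to \cite{Atiyah,BG}, in the form given by Cluckers and Miller \cite{CM}. The new point is an estimate for $E|F|^s$ when $s$ is large and close to the imaginary axis. It comes from a deformation along rays in logarithmic coordinates, which handles all the rates of growth at once.

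\smallskip

Section \ref{S:complex} shows that an estimate on moments of complex order implies (\ref{inversion}). Section \ref{S:tame} presents the tools from real geometry. The main theorem is proved in Section \ref{S:main}, and Section \ref{S:chaos} applies it to Wiener chaos.

\smallskip

Throughout, $C$ and $c$ denote positive constants that may change from line to line, $x^\pm=\max(\pm x,0)$, and logarithms and powers are principal branches.

\section{Moments of complex order}\label{S:complex}

For $s=\sigma+i\tau$ with $\sigma\geq0$ and $|s|\geq3$, we write
\[
L=\log|s|,\qquad h=h(s)=\sigma L-\frac\pi2|\tau|,\qquad R=R(s)=\sigma+\frac{|s|}{L}.
\]
The quantity $R$ plays the role of an error term. Note that $1\leq R\leq2|s|$ and $L+|s|^{1/2}\leq CR$. Also,
\begin{equation}\label{slogs}
\Re(s\log s)=\sigma L-|\tau|\,|\arg s|\geq h.
\end{equation}

\begin{definition}[Admissible variables]\label{D:adm}
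Let $F$ be a real random variable with finite moments of all orders, and set $M_\pm(s)=E[|F|^s\1_{\{\pm F>0\}}]$. We say that $F$ is {\sl admissible} if there are constants $p,C>0$ such that
\begin{equation}\label{adm}
|M_\pm(s)|\leq\exp\{p\,h^++CR\},\qquad\sigma\geq0,\quad|s|\geq3.
\end{equation}
\end{definition}

Only large values of $|s|$ matter in this definition. On the real axis, (\ref{adm}) merely says that $E|F|^k\leq C^kk^{pk}$, which is compatible with indeterminacy. Its content is a cancellation: on the curve $h=0$ it gives $|M_\pm(s)|\leq e^{o(|s|)}$, whereas $E|F|^\sigma$ may grow exponentially in $|s|$ along that curve.

\begin{prop}\label{P:inv}
Let $F$ be admissible. Then the series in (\ref{inversion}) converges absolutely for every $\e>0$, and (\ref{inversion}) holds.
\end{prop}

\begin{proof}
Absolute convergence follows from $E|F|^k\leq C^kk^{pk}$. Let $Y$ be $F^+$ or $F^-$, let $M$ be the corresponding function $M_\pm$, and put
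\[
\Psi(z)=E\Big[e^{-zY}-1+zY-\frac{z^2Y^2}2\Big],\qquad\Re z\geq0.
\]
We will show that $\Psi$ extends holomorphically to $\C\setminus(-\infty,0]$ and that, on this set,
\begin{equation}\label{laplace}
\Psi(z)=\lim_{\e\downarrow0}\sum_{k\geq3}\frac{(-z)^k}{k!}M(k)e^{-\e\ell_k}.
\end{equation}
For $t\neq0$, formula (\ref{inversion}) then follows by adding the cases $(Y,z)=(F^+,-it)$ and $(F^-,it)$. For $t=0$ it is trivial.

\smallskip

{\it Step 1: an integral representation.} Set $I(s,z)=\Gamma(-s)z^sM(s)$. The residue of $\Gamma(-s)$ at $s=k$ is $-(-1)^k/k!$. By Mellin inversion and a shift of the line of integration,
\[
e^{-u}-1+u-\frac{u^2}2=\frac1{2\pi i}\int_{\sigma=5/2}\Gamma(-s)u^s\,ds,\qquad u>0,
\]
where contours are oriented upwards. Fubini's theorem gives
\begin{equation}\label{barnes}
\Psi(z)=\frac1{2\pi i}\int_{\sigma=5/2}I(s,z)\,ds,\qquad z>0.
\end{equation}
Fix $\delta\in(0,\pi]$, and let $z$ vary in a compact subset of $\{z\neq0:|\arg z|\leq\pi-\delta\}$. We have $|\Gamma(-s)|=\pi/|\sin(\pi s)\Gamma(1+s)|$. Stirling's formula and (\ref{slogs}) give $\log|\Gamma(1+s)|\geq h-CR$. Hence, if $\sigma\geq5/2$, $|s|\geq3$ and $s$ is at distance at least $1/4$ from the integers,
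\begin{equation}\label{Ibound}
\log|I(s,z)|\leq-\delta|\tau|-h+p\,h^++CR.
\end{equation}

{\it Step 2: bending the contour.} Let $\mathcal C$ be the curve
\[
\sigma=\frac52+\frac{\pi|\tau|}{2\log(e+|\tau|)},\qquad\tau\in\R.
\]
There is no pole between the line $\sigma=5/2$ and $\mathcal C$. In that closed region, as $|\tau|\to\infty$, we have $R=o(|\tau|)$ and $-\frac\pi2|\tau|\leq h\leq o(|\tau|)$. For $z>0$ we may take $\delta=\pi$ in (\ref{Ibound}), which gives $\log|I|\leq-\frac\pi2|\tau|+o(|\tau|)$. We can therefore replace the line by $\mathcal C$ in (\ref{barnes}).

Since $L\geq\log(e+|\tau|)-e/|s|$, on $\mathcal C$ and to its right we have
\begin{equation}\label{hpos}
h\geq\frac52L-\frac{\pi e}2\geq0\qquad\text{for large }|s|.
\end{equation}
Thus (\ref{Ibound}) yields, for every $\delta$,
\begin{equation}\label{onC}
\log|I(s,z)|\leq-\delta|\tau|+o(|\tau|),\qquad s\in\mathcal C.
\end{equation}
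It follows that $\frac1{2\pi i}\int_{\mathcal C}I(s,z)\,ds$ is holomorphic on $\C\setminus(-\infty,0]$. It equals $\Psi(z)$ for $z>0$, hence for $\Re z>0$, and by continuity for $\Re z=0$, $z\neq0$. This is the announced extension.

\smallskip

{\it Step 3: inserting the weights.} The function $\Lambda(s)=s\log s\log\log s$ is holomorphic for $\sigma>1$. Since $\log\log s=\log L+O(1/L)$, relation (\ref{slogs}) gives
\begin{equation}\label{Lambda}
\Re\Lambda(s)\geq h\log L-C_0|s|,\qquad|s|\geq3,
\end{equation}
with an absolute constant $C_0$. Fix $0<\e\leq\delta/(4C_0)$, and let $s$ tend to infinity on or to the right of $\mathcal C$, at distance at least $1/4$ from the integers. From (\ref{hpos}) and $\sigma=(h+\frac\pi2|\tau|)/L$, we get $R=o(h+|\tau|)$ and, eventually, $|s|\leq2(h+|\tau|)$. By (\ref{Ibound}) and (\ref{Lambda}),
\[
\log\big|I(s,z)e^{-\e\Lambda(s)}\big|\leq-\frac\delta2|\tau|-\Big(\e\log L-p-\frac\delta2\Big)h+o(h+|\tau|)\leq-c|s|
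\]
for large $|s|$. We may thus close $\mathcal C$ on the right by the segments $\sigma=j+\frac12$ and let the integer $j$ tend to infinity. The residue theorem gives
\[
\frac1{2\pi i}\int_{\mathcal C}I(s,z)e^{-\e\Lambda(s)}\,ds=\sum_{k\geq3}\frac{(-z)^k}{k!}M(k)e^{-\e\ell_k}.
\]
On $\mathcal C$ we have $|s|\sim|\tau|$, and (\ref{hpos}) and (\ref{Lambda}) give $|e^{-\e\Lambda(s)}|\leq Ce^{\delta|s|/4}$ uniformly in $\e\leq\delta/(4C_0)$. By (\ref{onC}), dominated convergence applies as $\e\downarrow0$. This proves (\ref{laplace}).
\end{proof}

The same estimate shows that most of the moments are redundant.

\begin{prop}\label{P:muntz}
Let $F$ and $G$ be admissible, and let $A=\{k\geq2:E[F^k]=E[G^k]\}$. If
\begin{equation}\label{muntz}
\sum_{k\in A,\ k\ {\rm even}}\frac1{k\log k}=\sum_{k\in A,\ k\ {\rm odd}}\frac1{k\log k}=\infty,
\end{equation}
then $F$ and $G$ have the same law.
\end{prop}

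\begin{proof}
Let $H$ be one of the two functions $(M_+^F-M_+^G)\pm(M_-^F-M_-^G)$. It is holomorphic for $\sigma>0$ and satisfies a bound of the form (\ref{adm}). According to the sign, it vanishes at the even or at the odd elements of $A$.

The map $s\mapsto w=s\log s$ is injective on the convex set $\{\sigma>1\}$, because its derivative has positive real part. It tends to infinity with $s$, and on the line $\sigma=1$ one has $\Re w=\frac12\log(1+\tau^2)-\tau\arctan\tau\leq0$. Its image therefore contains the half-plane $\{\Re w>0\}$. Denote by $s(w)$ the inverse map on this half-plane.

By (\ref{slogs}), for $s=s(w)$ with $|s|\geq3$ we have $h^+\leq\Re w$ and $R\leq\Re w+3|s|/L$. Moreover, $|w|\sim|s|L$ and $\log|w|\sim L$. Hence, for large $|w|$,
\[
\log|H(s(w))|\leq C\Re w+\frac{C|w|}{\log^2|w|}.
\]
On the other hand, considering separately the cases $\Re w\geq|w|/2$ and $\Re w<|w|/2$, we see that for large $|w|$
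\[
\Re\frac w{\log(e+w)}=\frac{\Re w\,\log|e+w|+\Im w\,\arg(e+w)}{|\log(e+w)|^2}\geq\frac{c|w|}{\log^2|w|}.
\]
So $H(s(w))\exp\{-C'w-C'w/\log(e+w)\}$ is bounded on the half-plane when $C'$ is large enough. By (\ref{muntz}), its zeros $w=k\log k$ violate the Blaschke condition, and therefore $H\equiv0$.

We conclude that $M_\pm^F=M_\pm^G$. By uniqueness of the Mellin transform, the two laws agree on $\R\setminus\{0\}$, hence on $\R$.
\end{proof}

\section{Semialgebraic functions and Gaussian polynomials}\label{S:tame}

A function on $\R^n$ is {\sl semialgebraic} if its graph is a finite union of sets, each defined by finitely many polynomial equations and inequalities. We refer to \cite{BCR} for background. Our argument applies to the following class.

\begin{definition}[Tame variables]\label{D:tame}
A random variable is {\sl tame} if it has the law of $f(Z)$, where $Z$ has a density $ge^{-V}$ on some $\R^n$, and $f,g,V$ are semialgebraic functions such that
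\[
g\geq0,\qquad V\geq1,\qquad|f|\leq CV^p\quad\text{for some }C,p\geq1.
\]
\end{definition}

Taking $V(x)=1+|x|^2/2$ and $g$ constant, we see that every polynomial in a Gaussian vector is tame. So is every semialgebraic function of polynomial growth. Examples are a maximum of finitely many polynomials, an ordered eigenvalue of a symmetric matrix with polynomial entries, and the output of a finite ReLU network with Gaussian weights.

We will use the {\sl rectilinear preparation theorem} of Cluckers and Miller \cite[Theorem 1.5]{CM}. It is proved there for families of globally subanalytic functions. We state the case without parameters, and discard the pieces of lower dimension.

\begin{thm}[See \cite{CM}]\label{T:CM}
Let $\mathcal F$ be a finite set of semialgebraic functions on a semialgebraic set $S\subset\R^n$. Up to a Lebesgue null set, $S$ is a finite disjoint union of sets $\Phi(B\times(0,1)^m)$, where $0\leq m\leq n$, $B\subset(0,1)^{n-m}$ is open and $\Phi$ is an analytic diffeomorphism onto its image, with the following property. The Jacobian of $\Phi$ and the functions $f\circ\Phi$, $f\in\mathcal F$, all have the form
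\[
(y,u)\mapsto\kappa\,u_1^{r_1}\cdots u_m^{r_m}\,U(\psi(y,u)).
\]
Here $\kappa\in\R$, the $r_i$ are rational, $\psi$ is a bounded map whose components are monomials in $(y,u)$ with rational exponents, and $U$ is positive and real analytic near the closure of the range of $\psi$.
\end{thm}

This result reduces the moments of a tame variable to one-dimensional integrals of the following kind.

\begin{definition}\label{D:model}
Let $p,A\geq1$ and $0<\delta<\pi/3$. A {\sl model integral with constants} $(p,A,\delta)$ is a function
\begin{equation}\label{model}
J(s)=\int_0^\infty\exp\big\{s\big(\lambda\rho+\alpha(\rho)\big)-e^{\rho+\beta(\rho)}\big\}\,w(\rho)\,d\rho,
\end{equation}
where $0\leq\lambda\leq p$, the functions $\alpha,\beta,w$ are holomorphic on the sector $\{\rho\neq0:|\arg\rho|<\delta\}$ and real on $(0,\infty)$, and on that sector
\[
|\alpha(\rho)|\leq A,\qquad|\beta(\rho)|\leq A,\qquad|w(\rho)|\leq Ae^{A|\rho|}.
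\]
\end{definition}

\begin{lemma}\label{L:mixture}
Let $F$ be tame. Then $F$ has finite moments of all orders and, for $\sigma\geq0$,
\[
M_+(s)=M_0(s)+\int J_\xi(s)\,\nu(d\xi),
\]
where $|M_0(s)|\leq C^\sigma$, $\nu$ is a finite measure, and the $J_\xi$ are model integrals with the same constants. The same holds for $M_-$.
\end{lemma}

\begin{proof}
Since $-F$ is tame, it suffices to consider $M_+$. The set $\{0<f\leq1\}$ contributes to $M_0$. Apply Theorem \ref{T:CM} to $f,g,V$ on $S=\{f>1,\ g>0\}$, and consider one of the finitely many pieces. In the variables $t_i=-\log u_i\in(0,\infty)$, we have
\[
f=e^{b\cdot t+\alpha},\qquad V=e^{a\cdot t+\beta},\qquad g\,dx=e^{v\cdot t+\gamma}\,dy\,dt,
\]
where $a,b,v\in\R^m$. Each of $\alpha,\beta,\gamma$ is a constant plus a sum of functions $\log U\circ\psi$, and is in particular bounded.

Letting $t_i\to\infty$ in $1<f\leq CV^p$, we find that $0\leq b_i\leq pa_i$. Let $T=\{i:a_i>0\}$. If $T$ is empty, then $f$ is bounded on the piece, which contributes to $M_0$. Assume now that $T$ is not empty. For $i\notin T$ we have $a_i=b_i=0$, so the integrability of $ge^{-V}$ forces $v_i<0$. Write
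\[
(t_i)_{i\in T}=\rho\,\omega,\qquad\rho>0,\qquad\omega\in\Big\{\omega\in(0,\infty)^T:\sum_{i\in T}a_i\omega_i=1\Big\}.
\]
Lebesgue measure becomes $\rho^{|T|-1}d\rho\,d\omega$, where $d\omega$ is a finite measure on this bounded simplex. Let $\xi=(y,(t_i)_{i\notin T},\omega)$, and let $\nu$ be the finite measure $dy\,\prod_{i\notin T}(e^{v_it_i}dt_i)\,d\omega$. For fixed $\xi$, the integral of $f^se^{-V}g$ with respect to $\rho$ has the form (\ref{model}), with
\[
\lambda=\sum_{i\in T}b_i\omega_i\in[0,p],\qquad w(\rho)=\rho^{|T|-1}\exp\Big\{\rho\sum_{i\in T}v_i\omega_i+\gamma\Big\}.
\]

It remains to extend $\alpha,\beta,\gamma$ to a sector, uniformly in $\xi$. As a function of $\rho$, each component of $\psi$ has the form $\chi e^{-\mu\rho}$. Since $\psi$ is bounded, we have $\mu\geq0$ and $|\chi|\leq\sup|\psi|$. For $r>0$ and $|\vartheta|\leq\pi/3$,
\[
\big|e^{-\mu re^{i\vartheta}}-e^{-\mu r}\big|\leq|\vartheta|\,\mu r\,e^{-\mu r/2}\leq|\vartheta|.
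\]
Thus, for $|\arg\rho|<\delta$, the continuation of $\psi$ stays within distance $C\delta$ of the range of $\psi$, whatever the value of $\xi$. Now $\log U$ has a bounded holomorphic extension to a complex neighbourhood of the compact closure of this range. A single small $\delta$ and a single large $A$ therefore work for all $\xi$.

For real $s$ these computations are justified by Tonelli's theorem, and they show that the moments are finite. Fubini's theorem then covers complex $s$.
\end{proof}

\section{An inversion formula for moments}\label{S:main}

The next lemma is the key estimate of the paper. It is important that it be uniform in $\lambda$, and in particular as $\lambda\to0$.

\begin{lemma}\label{L:key}
There is $C=C(p,A,\delta)$ such that every model integral with constants $(p,A,\delta)$ satisfies
\[
|J(s)|\leq\exp\{p\,h^++CR\},\qquad\sigma\geq0,\quad|s|\geq3.
\]
\end{lemma}

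\begin{proof}
All constants below depend only on $(p,A,\delta)$. For bounded $s$ the claim is clear, so we take $|s|$ large. Since $J(\bar s)=\overline{J(s)}$, we may assume that $\tau\geq0$.

Write $\rho=x+i\theta$. By Cauchy's estimates, there is $K\geq1$ such that the half-strip $\{x\geq K,\ 0\leq\theta\leq\pi/2\}$ lies in the sector and $|\alpha'|,|\beta'|\leq K/x$ on it. Since $\alpha$ and $\beta$ are real on the real axis, on this half-strip we have
\begin{equation}\label{imag}
|\Im\alpha(x+i\theta)|\leq\frac{K\theta}x,\qquad|\Im\beta(x+i\theta)|\leq\frac{K\theta}x.
\end{equation}
Put
\[
\eta=\frac\sigma{|s|}+\frac{2\pi K}L,\qquad\theta_0=\frac\pi2-\eta,\qquad u=(x-L)^+.
\]
Then $R\leq\eta|s|\leq2\pi KR$. For large $|s|$ we also have $\theta_0>0$ and $L/2\geq K$.

\smallskip

{\it Step 1: the term $e^{\rho+\beta}$.} If $x\geq L/2$ and $0\leq\theta\leq\theta_0$, then (\ref{imag}) gives
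\[
|\theta+\Im\beta|\leq\theta_0+\frac{\pi K}L\leq\frac\pi2-\frac\eta2.
\]
Since $e^L=|s|$, it follows that
\begin{equation}\label{decay}
\Re e^{\rho+\beta}\geq e^{x-A}\sin(\eta/2)\geq cRe^{x-L}.
\end{equation}
If instead $\rho$ is in the sector and $x\leq L/2$, then $|e^{\rho+\beta}|\leq e^A|s|^{1/2}\leq CR$. In both cases,
\begin{equation}\label{potential}
-\Re e^{\rho+\beta}\leq CR-cRe^u.
\end{equation}

{\it Step 2: the contour.} We construct a path of integration on which
\begin{equation}\label{phase}
\Re\big[s(\lambda\rho+\alpha(\rho))\big]\leq p\,h^++CR(1+u).
\end{equation}
If $\lambda L\leq pK$, we keep the real half-line. The left-hand side of (\ref{phase}) is then at most $\sigma(pK+pu+A)$, as required.

Otherwise $x_0=pK/\lambda$ belongs to $[K,L)$. We follow the real axis from $0$ to $x_0$, then the vertical segment from $x_0$ to $x_0+i\theta_0$, and then the horizontal half-line to the right. This change of path is justified by (\ref{decay}). On the first part, the left-hand side of (\ref{phase}) is at most $\sigma(pK+A)$. On the other two parts, by (\ref{imag}), it is at most $A\sigma+\varphi(x,\theta)$, where
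\[
\varphi(x,\theta)=\sigma\lambda x-\tau\theta\Big(\lambda-\frac Kx\Big).
\]
On the vertical segment we have $K/x_0\leq\lambda$, so that $\varphi\leq pK\sigma$. On the horizontal half-line, for $x\geq L$,
\[
\varphi(x,\theta_0)\leq\lambda\Big(\sigma L-\frac\pi2\tau\Big)+\lambda\tau\eta+\frac{\pi K\tau}{2L}+p\sigma u\leq p\,h^++CR(1+u).
\]
Finally, $x\mapsto\varphi(x,\theta_0)$ is convex. On $[x_0,L]$ it is therefore bounded by the larger of its values at the endpoints, both of which have just been estimated. This proves (\ref{phase}).

\smallskip

{\it Step 3: conclusion.} On the path we have $|\rho|\leq L+u+2$, so $|w(\rho)|\leq e^{CR(1+u)}$. Together with (\ref{potential}) and (\ref{phase}), this bounds the modulus of the integrand by
\[
\exp\big\{p\,h^++R\big(C(1+u)-ce^u\big)\big\}\leq\exp\{p\,h^++C'R-u\},
\]
where we used $R\geq1$. The part of the path on which $u=0$ has length at most $L+2\leq CR$. Integrating gives the desired bound.
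\end{proof}

We can now state the main result of the paper.

\begin{thm}\label{T:main}
Every tame random variable $F$ is admissible and satisfies
\[
E[e^{itF}]=\lim_{\e\downarrow0}\ \sum_{k=0}^\infty\frac{(it)^k}{k!}\,E[F^k]\,e^{-\e\ell_k},\qquad t\in\R.
\]
In particular, this holds for every polynomial in finitely many jointly Gaussian variables. Two tame variables with the same moments, or equivalently with the same cumulants, have the same law. It is even enough that their moments agree on a set of orders satisfying (\ref{muntz}).
\end{thm}

\begin{proof}
Integrating the bound of Lemma \ref{L:key} against the finite measure of Lemma \ref{L:mixture} gives (\ref{adm}). The other assertions are Propositions \ref{P:inv} and \ref{P:muntz}.
\end{proof}

\begin{rem}
\begin{enumerate}
\item For {\sl homogeneous} polynomials of a given degree $d$, determinacy is elementary. Indeed, if $Z$ is a standard Gaussian vector, then $P(Z)=|Z|^dP(Z/|Z|)$ is the product of a known variable and an independent bounded one. There is no such factorization for a general polynomial.
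\item Let $Z$ be standard normal. By \cite{Berg}, infinitely many laws have the moments of $Z^3$. Exactly one of them is tame, and (\ref{inversion}) selects it.
\item If $F\geq0$ is tame, the proof of Proposition \ref{P:inv} shows that $E[e^{-zF}]$ extends holomorphically to $\C\setminus(-\infty,0]$, and that the same weights sum its perturbation series on this whole domain.
\end{enumerate}
\end{rem}

\section{Cumulants and laws on Wiener chaos}\label{S:chaos}

\subsection{General statement}

Let $X=\{X(e):e\in\mathfrak H\}$ be an isonormal Gaussian process over an infinite-dimensional real separable Hilbert space. Let $\mathcal W_d$ be the sum of its Wiener chaoses of orders $0,\ldots,d$. We say that $F\in\mathcal W_d$ has {\sl rank at most $n$} if $F=P(X(e_1),\ldots,X(e_n))$ for some orthonormal $e_1,\ldots,e_n$ and some polynomial $P$ of degree at most $d$. Equivalently, all the kernels of $F$ are tensors over one $n$-dimensional subspace of $\mathfrak H$. Elements of finite rank are dense in every chaos.

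\begin{thm}\label{T:vectors}
Let $F$ and $G$ be random vectors whose components belong to $\mathcal W_d$ and have rank at most $n$.
\begin{enumerate}
\item[(i)] If $F$ and $G$ have the same length and the same joint cumulants, then they have the same law.
\item[(ii)] $F$ and $G$ are independent if and only if every joint cumulant involving components of both vectors vanishes.
\item[(iii)] If $F$ and $G$ are scalar, then $E[G|F]=0$ if and only if $E[GF^k]=0$ for every $k\geq0$.
\end{enumerate}
In each case it suffices to check the conditions up to a finite order, which depends only on $n$, $d$ and the lengths of the vectors.
\end{thm}

\begin{proof}
For (i), apply Theorem \ref{T:main} to $\langle a,F\rangle$ and $\langle a,G\rangle$ for every vector $a$. For (ii), let $G'$ be a copy of $G$ built from Gaussian variables independent of $F$. The condition says that $(F,G)$ and $(F,G')$ have the same joint cumulants, so (i) applies.

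For (iii), necessity is clear. Conversely, suppose that the conditions hold and that $G\neq0$. Then $E[G^+]=E[G^-]>0$. Under each of the two probability measures with densities $G^\pm/E[G^+]$, the variable $F$ is tame, and its moments are the same under both. By Theorem \ref{T:main} its two laws coincide, which means that $E[G|F]=0$.

Finally, the components of $F$ and $G$ are polynomials in one standard Gaussian vector, whose dimension depends only on $n$ and on the lengths. All the conditions are polynomial equations in the coefficients. By Hilbert's basis theorem, finitely many of them imply the others.
\end{proof}

\begin{rem}
For two multiple integrals, independence is equivalent to ${\rm Cov}(F^2,G^2)=0$, see \cite{RS}. Part (ii) gives a finite criterion for arbitrary polynomials. This is the setting of the unlinking problem of Kagan, Linnik and Rao \cite{KLR}, whose hypothesis of independence thus becomes a finite system of algebraic equations.
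\end{rem}

\subsection{Finitely many cumulants, and limit theorems}

For $F\in\mathcal W_d$, we measure the distance to rank $n$ by
\[
r_n(F)=\inf\big\|F-E[F\,|\,X(e_1),\ldots,X(e_n)]\big\|_{L^2},
\]
where the infimum runs over orthonormal $n$-tuples. We write $W_2$ for the quadratic Wasserstein distance between laws, and $\kappa_j$ for the $j$th cumulant.

\begin{thm}\label{T:finite}
Fix $n,d\geq1$, and put $D=\binom{n+d}d$.
\begin{enumerate}
\item[(i)] There is a set $\mathcal K$ of at most $4D+2$ integers with the following property. If $F,G\in\mathcal W_d$ have rank at most $n$ and $E[F^k]=E[G^k]$ for all $k\in\mathcal K$, then $F$ and $G$ have the same law.
\item[(ii)] There are $N\geq2$, $C>0$ and $\vartheta\in(0,1]$, depending only on $n$ and $d$, such that for all $F,G\in\mathcal W_d$ with $E[F^2]\leq1$ and $E[G^2]\leq1$,
\begin{equation}\label{rate}
W_2(F,G)\leq C\Big(\max_{j\leq N}|\kappa_j(F)-\kappa_j(G)|+r_n(F)+r_n(G)\Big)^\vartheta.
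\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
Let $Z$ be a standard Gaussian vector in $\R^n$. We identify a pair $(P,Q)$ of polynomials of degree at most $d$ with a point of $\R^{2D}$, and we use the norm induced by $L^2$. Each difference $\Delta_k(P,Q)=E[P(Z)^k]-E[Q(Z)^k]$ is a polynomial on $\R^{2D}$. By Theorem \ref{T:main}, the set $\mathcal Z$ of pairs with equal laws is the common zero set of the $\Delta_k$. In particular, $\mathcal Z$ is algebraic.

(i) Let $\mathcal V$ be a real algebraic set strictly containing $\mathcal Z$. On each irreducible component of $\mathcal V$ not contained in $\mathcal Z$, choose a point outside $\mathcal Z$. By Proposition \ref{P:muntz}, the integers $j\geq2$ for which both $\Delta_{2j}$ and $\Delta_{2j+1}$ vanish at such a point satisfy $\sum1/(j\log j)<\infty$. There are finitely many chosen points, and the sum over all $j\geq2$ diverges. Hence there is a $j$ such that none of them belongs to
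\[
\mathcal V'=\mathcal V\cap\{\Delta_{2j}=\Delta_{2j+1}=0\}.
\]
Each component of $\mathcal V'$ not contained in $\mathcal Z$ is then a proper algebraic subset of a component of $\mathcal V$ not contained in $\mathcal Z$, and so has smaller dimension. Starting from $\mathcal V=\R^{2D}$, we reach $\mathcal Z$ in at most $2D+1$ steps. Each step uses two moments.

(ii) Let $N=\max\mathcal K$, and put $\Delta(P,Q)=\max_{j\leq N}|\kappa_j(P(Z))-\kappa_j(Q(Z))|$. By (i), the continuous semialgebraic functions $\Delta$ and ${\rm dist}(\cdot,\mathcal Z)$ have the same zero set. The \L{}ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} states that, on a compact semialgebraic set, each of two such functions is bounded by a constant times a positive power of the other. Thus ${\rm dist}(\cdot,\mathcal Z)\leq C\Delta^\vartheta$ on $\{\|P\|\leq1,\ \|Q\|\leq1\}$, for some $\vartheta\in(0,1]$. If $(P',Q')$ is a point of $\mathcal Z$ nearest to $(P,Q)$, then
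\[
W_2(P(Z),Q(Z))\leq\|P-P'\|+\|Q-Q'\|\leq C\Delta(P,Q)^\vartheta.
\]
This is (\ref{rate}) for variables of rank at most $n$.

In general, the conditional expectations defining $r_n$ belong to the unit ball of $\mathcal W_d$ and have rank at most $n$. By hypercontractivity \cite[Ch.~V]{Janson}, the cumulants of order at most $N$ are Lipschitz on this ball. Applying the previous bound to these conditional expectations, and using the triangle inequality, we obtain (\ref{rate}).
\end{proof}

\begin{rem}
\begin{enumerate}
\item Let $G\in\mathcal W_d$ have rank at most $n$, and let $F_k\in\mathcal W_d$ satisfy $r_n(F_k)\to0$. Then $F_k\to G$ in law if and only if $\kappa_j(F_k)\to\kappa_j(G)$ for $j=1,\ldots,N$. Sufficiency follows from (\ref{rate}) after rescaling. Necessity holds because a tight sequence in $\mathcal W_d$ is bounded in every $L^p$. The cumulants in this criterion can be computed by the formulae of \cite{NPcum}.
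\item For $d\geq2$, the number of moments in (i) must grow with $n$. Indeed, the variables $\sum_{i\leq n}a_i(X(e_i)^2-1)$, with $0<a_1<\cdots<a_n$, have distinct laws. By invariance of domain, fewer than $n$ moments cannot separate them.
\item The proof bounds the cardinality of $\mathcal K$, but gives no explicit value for $N$ or $\vartheta$.
\end{enumerate}
\end{rem}

\subsection{Iterated Brownian integrals}

We end by showing that the inversion formula is not confined to finite rank. Let $B=(B^1,\ldots,B^m)$ be a standard Brownian motion, fix $q\geq1$ and real coefficients $a_{i_1\ldots i_q}$, and consider the combination of iterated Stratonovich integrals
\begin{equation}\label{iterated}
F=\sum_{i_1,\ldots,i_q=1}^ma_{i_1\ldots i_q}\int_{0<t_1<\cdots<t_q<1}\circ\,dB^{i_1}_{t_1}\cdots\circ dB^{i_q}_{t_q}.
\end{equation}
By the shuffle product formula, this class contains the products of L\'evy areas and of their analogues of higher order.

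We use the following known facts. The iterated integrals of orders at most $q$ over $[0,t]$ form a Brownian motion $S_t$ on the free nilpotent Lie group of step $q$, see \cite{Baudoin}. One has $F=P(S_1)$, where $P$ is continuous and homogeneous of degree $q$ for the dilations of the group, and $P(S_t)$ has the law of $t^{q/2}F$. Write $|x|$ for the Carnot--Carath\'eodory norm. Then $|P(x)|\leq C|x|^q$, and the ball of radius $r$ has Haar measure $Cr^\nu$ for some integer $\nu\geq1$. The density $p_t$ of $S_t$ extends holomorphically to times $z=re^{i\theta}$ with $|\theta|<\pi/2$, and
\begin{equation}\label{heat}
|p_z(x)|\leq Cr^{-\nu/2}(\cos\theta)^{-\nu}\exp\{-c|x|^2\cos\theta/r\}.
\end{equation}
See \cite[Ch.~IV]{VSC} for real times, and \cite[Proposition 4.1]{CCO} for the passage to complex times.

\begin{prop}
Every variable of the form (\ref{iterated}) is admissible. It therefore satisfies (\ref{inversion}), and its cumulants determine its law among all tame variables and all variables of the form (\ref{iterated}).
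\end{prop}

\begin{proof}
By symmetry, it suffices to bound $M_+(s)$ for $\tau\geq0$ and large $|s|$. Scaling gives, for $z>0$,
\[
M_+(s)=z^{-qs/2}\int_{\{P>0\}}P(x)^sp_z(x)\,dx.
\]
By (\ref{heat}) and analytic continuation, this identity holds for $\Re z>0$. Take $z=e^{-i(\pi/2-\eta)}$ with $\eta=R/|s|$, so that $1/L\leq\eta<\pi/2$. Then
\[
|M_+(s)|\leq e^{-(\pi/2-\eta)q\tau/2}\,C^{1+\sigma}\eta^{-\nu}\int|x|^{q\sigma}e^{-c\eta|x|^2}dx.
\]
The last integral equals $C(c\eta)^{-(q\sigma+\nu)/2}\,\Gamma((q\sigma+\nu)/2)$. Since $(1+\sigma)/\eta\leq|s|$, it is at most $(C|s|)^{(q\sigma+\nu)/2}$. Using $\eta\tau\leq R$, we obtain $|M_+(s)|\leq\exp\{\frac q2h+CR\}$, which implies (\ref{adm}).
\end{proof}

\end{document}
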